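\documentclass{article}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}{Example}
\newtheorem{definition}{Definition}
\newtheorem{result}{Main Result}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\rank}{\mathrm{rank}}

\title{Forgetting at the Right Price: A Fast Deterministic Algorithm\\ for the $k$-Server Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A basic requirement of an online algorithm is that it should not slow down as it runs. For the $k$-server problem on general metric spaces, this requirement has been hard to meet. The work function algorithm has the optimal competitive ratio $k$, but its state grows with the number of requests or the size of the space. Fast deterministic algorithms have been known for two servers since 1991. For general $k$, the known fast competitive algorithm is the randomized Harmonic algorithm, whose best known ratio is $2k^4$.

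We give a deterministic algorithm that is $8k^3$-competitive on every metric space, stores $O(k)$ points and numbers, and serves each request in $O(k^2)$ time. To our knowledge, it is the first deterministic competitive algorithm for general $k$ whose time and memory are polynomial in $k$ alone.

The main ingredient is a rule for forgetting old requests, with prices loosely inspired by the proportional rewards that Banerjee, Goel and Krishnaswamy use to stop researchers from withholding partial progress. Remembered requests take part in a race in which the price of leaving is a distance and earlier requests are charged faster than later ones. We show that a list of fewer than $2k$ requests is then enough: over any period, it loses track of an offline server by at most the charge accrued in that period, and the total charge is at most twice the offline cost.
\end{abstract}

\section{Introduction}
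\label{sec:intro}

The $k$-server problem of Manasse, McGeoch and Sleator \cite{MMS} is a central model of online decision making. Its deterministic competitive ratio is now known. No algorithm beats $k$ \cite{MMS}, and Coester, Koutsoupias and Zbysi\'nski \cite{CKZ} recently showed that the work function algorithm attains $k$. However, that algorithm needs either a table indexed by server configurations or a flow computation over the past requests. Its cost per request is therefore not bounded in terms of $k$.

The search for \emph{fast} competitive algorithms is almost as old as the problem. Irani and Rubinfeld \cite{IR} and Chrobak and Larmore \cite{CLfast} found deterministic algorithms for two servers that take constant time per request. For general $k$, Bartal and Grove \cite{BG} observed that the randomized Harmonic algorithm was the only memoryless and time-efficient algorithm known to be competitive. Huang \cite{Huang} has just improved its ratio from exponential to $2k^4$. The following question has, to our knowledge, remained open.
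\begin{quote}
\emph{Is there a deterministic algorithm that is competitive on every metric space, and whose memory and time per request are polynomial in $k$ alone?}
\end{quote}
We answer it affirmatively by establishing two claims.
\begin{itemize}[nolistsep]
\item \emph{If forgetting is priced correctly, a list of $O(k)$ past requests keeps track of every offline solution.}
\item \emph{Such a list suffices to serve the requests, deterministically, with ratio $O(k^3)$.}
\end{itemize}

\subsection{A Model for Servers with Small Memory}
\label{ssec:model}

There are $k$ servers in a metric space $(M,d)$, which may be infinite and unbounded. Requests are points of $M$ and arrive one at a time. Each must be served, before the next is seen, by moving a server to it. The cost is the total distance moved. We write $\OPT$ for the least cost of serving the whole sequence from the same starting positions. An algorithm with cost $\ALG$ is \emph{$c$-competitive} if $\ALG\le c\cdot\OPT+c_0$ on every sequence, where $c_0$ depends only on the starting positions.

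The algorithm knows nothing about $M$ in advance. It can store points it has seen and ask for the distance between two stored points. A word of memory holds a point or a number. A distance query, an arithmetic operation and a comparison each take unit time. Section \ref{sec:additional} shows that short numbers suffice, so no history is hidden in their digits.

A useful analogy is the treasure-hunt game of Banerjee, Goel and Krishnaswamy \cite{BGK}. There, agents race along a line of subtasks, and an agent may hold a run of solved but unpublished \emph{captive} subtasks. Their remedy is to reward each subtask in proportion to its difficulty. Every subtask then pays at the same rate. As long as earlier subtasks are weighted at least as heavily as later ones, holding captive subtasks does not pay.

Our rule for managing memory can be described in similar terms. The line is the list of remembered requests, in order of arrival. The agents are the $k$ offline servers, and the captive entries of a server are the remembered requests that it served. The difficulty of forgetting an entry is its distance to the entry that replaces it.

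\begin{definition}[\textbf{The Forgetting Race}]
\label{def:race}
Every remembered request has a \emph{height}, initially $0$. Its \emph{rank} is the number of remembered requests that are newer. While the list is over capacity, each height rises at a speed equal to the rank. A request is forgotten when its height exceeds that of a newer request by the distance between them.
\end{definition}

Thus every link between consecutive entries is charged at the same unit rate, whatever its length. An offline server with $j$ captive entries spans at least $j-1$ links, so it is charged at rate at least $j-1$. We will see that it can pay only with distance it has already travelled.

\subsection{Two Warmup Examples}
\label{ssec:examples}

The following examples show why both prices and graded speeds are needed. Let $k=2$, and let the list hold at most $n-1\ge2$ entries. The space consists of two groups of $n-1$ points, with distance $1$ inside a group and $\Delta\gg n$ between groups. Requests come in blocks. Each block lists all points of one group, and the groups alternate. With one server in each group, the offline cost is at most $n-1$ per block.

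\begin{example}
If the oldest entry is always the one forgotten, then any algorithm that keeps its servers on remembered points pays at least $\Delta$ in every block after the first.
\end{example}

\begin{proof}
At the end of a block, the list holds exactly the points of that block. The next request is at distance $\Delta$ from all of them.
\end{proof}

A natural repair is to let distant entries survive longer. This fails if all entries are charged at one speed.

\begin{example}
Suppose that, on overflow, all old heights rise at the same speed, and every entry whose height reaches its distance to the new request is forgotten. Starting from a full block at height $0$, the same lower bound of $\Delta$ per block holds.
\end{example}

\begin{proof}
The first request of the next block raises all old heights to $\Delta$, and all old entries are forgotten. The rest of the block fits in the list without overflow. So the list again holds a full block at height $0$.
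\end{proof}

In the race of Definition \ref{def:race}, by contrast, any $n$ entries include two from the same group. Their speeds differ by at least $1$, so the race ends within one unit of time, regardless of $\Delta$.

\subsection{Overview of the Results}
\label{ssec:overview}

\noindent\textbf{The Forgetting Race on the Line of Requests:} We first bound what is lost by forgetting. The \emph{rise} of a race is the amount by which it raises the oldest entry.

\begin{result}
Suppose a race is run whenever the list reaches $2k$ entries. On every metric space and request sequence, the total rise of all races is at most $2\,\OPT$.
\end{result}

\noindent Some remarks (see Section \ref{sec:race}):
\begin{itemize}[nolistsep]
\item \emph{What the rise measures:} Every past request remains within distance $r$ of some remembered request, where $r$ is the total rise since it arrived.
\item \emph{No dependence on scale:} The bound does not involve the aspect ratio of the space or the length of the sequence.
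\end{itemize}

\medskip
\noindent\textbf{Serving Requests in General Metric Spaces:} The list and its heights define a tree with fewer than $2k$ leaves. We run the Double Coverage algorithm on this changing tree.

\begin{result}
There is a deterministic $k$-server algorithm that is $8k^3$-competitive on every metric space, uses $O(k)$ words of memory, and takes $O(k^2)$ time per request.
\end{result}

\noindent Some remarks (see Sections \ref{sec:serve}, \ref{sec:efficiency} and \ref{sec:additional}):
\begin{itemize}[nolistsep]
\item \emph{Comparison with Harmonic:} The ratio improves by a factor of order $k$ on the bound $2k^4$ of \cite{Huang}. Since no randomness is used, it holds against every type of adversary. Harmonic remains faster, at $O(k)$ time per request.
\item \emph{A shorter list:} Remembering only $k$ requests already gives ratio $2k^4$ (Corollary \ref{cor:ratio}).
\item \emph{Short numbers:} If distances are integers bounded by $\Delta$, the ratio $8k^3$ is achieved with numbers of $O(\log (k\Delta))$ bits (Theorem \ref{thm:bits}).
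\end{itemize}

\medskip
\noindent\textbf{Technical Novelty:} Running a tree algorithm on a few remembered points meets two obstacles. First, forgetting a point can lose an offline server or disconnect a cluster. It is tempting to charge this damage to the algorithm's own movement, but that is circular. The race charges it directly to the offline solution. Second, the tree changes at every request, and the usual potential function is sensitive to such changes. We lift all servers, online and offline, by the rise of each race. After this lift, no distance in the tree increases, so changing the tree costs nothing in the potential.

\subsection{Related Work}
\label{ssec:related}

Fiat, Rabani and Ravid \cite{FRR} gave the first competitive algorithm for general metrics, with a ratio exponential in $k$. The work function algorithm has ratio at most $2k-1$ by \cite{KP}, and exactly $k$ by \cite{CKZ}. Faster implementations are known \cite{RS22}, but their running time still depends on the input. Truncating the history to a fixed window destroys competitiveness \cite{RM}. Recent randomized algorithms have polynomial running time on finite spaces \cite{CC,OAI}. Their time depends on the size of the space, and their guarantees are against oblivious adversaries.

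Among algorithms with a small state, Double Coverage is $k$-competitive on lines and trees \cite{CKPV,CLtree}, and a random walk is $k$-competitive on resistive spaces \cite{CDRS}. Harmonic works on all spaces. Its ratio is at least $k(k+1)/2$ \cite{RS94}, and the upper bounds are $O(2^k\log k)$ \cite{BG} and now $2k^4$ \cite{Huang}. Deterministic memoryless algorithms are not competitive. See \cite{CFK} for this fact and for a discussion of the trade-off between ratio and efficiency.

Several of our tools are borrowed. From \cite{BGK} we take the idea of pricing by difficulty and the term \emph{captive}. We use none of its theorems, and our race is deterministic. Evicting an item once its accumulated charge reaches its cost is familiar from Balance \cite{MMS} and Greedy-Dual \cite{Young}. Those rules charge all items at one speed. Our tree is a single-linkage tree \cite{GR} with raised leaves, and the lifting maps are of the kind used to interleave merge trees \cite{MBW}. Online algorithms on changing trees appear in \cite{BCLLM,BCR}. The algorithm we run on the tree, and its potential function, are due to Chrobak and Larmore \cite{CLtree}.

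\medskip
\noindent\textbf{Outline:} Section \ref{sec:race} analyzes the race. Section \ref{sec:serve} defines the server algorithm and bounds its ratio, and Section \ref{sec:efficiency} bounds its time and memory. Section \ref{sec:discussion} discusses what remains open. The version with short numbers is in Section \ref{sec:additional}.

\section{The Forgetting Race on the Line of Requests}
\label{sec:race}

\subsection{Formal Description of the Race}
\label{ssec:formal}

Fix an integer $n>k$. The race is defined as follows.
\begin{itemize}
\item \textbf{State:} A list $S=(s_0,s_1,\ldots)$ of at most $n-1$ \emph{entries}, newest first, so that $\rank(s_i)=i$. Each entry is a point of $M$ with a height $h(s)\ge0$. Initially the list holds the $k$ starting positions, in any order, at height $0$. Whenever an entry is forgotten, a newer entry is named as its \emph{heir}.

\item \textbf{Insertion:} On a request $u$, put $u$ at the front of the list with $h(u)=0$. Forget every older entry $s$ with $h(s)\ge d(s,u)$, with heir $u$.

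\item \textbf{Race:} If the list now has $n$ entries, define the \emph{slacks}
\[
\sigma_{ij}=d(s_i,s_j)-h(s_j)+h(s_i),\qquad i<j.
\]
Take a pair $i<j$ that minimizes $\sigma_{ij}/(j-i)$, and a \emph{duration} $t$ with $0\le t\le\sigma_{ij}/(j-i)$. Raise $h(s_l)$ by $lt$ for every $l$. Then forget $s_j$, with heir $s_i$.

\item \textbf{Accounting:} The \emph{residue} of the race is $e=\sigma_{ij}-(j-i)t\ge0$, and its \emph{rise} is $\rho=(n-1)t+e$. If no race is run, set $t=e=\rho=0$. Let $R$ be the sum of $\rho$ over all requests.
\end{itemize}
The race is \emph{exact} if we always take $t=\sigma_{ij}/(j-i)$, so that $e=0$. This is the race of Definition \ref{def:race}. Other durations are needed only in Section \ref{sec:additional}.

Call a list \emph{balanced} if $h(s_0)=0$ and
\begin{equation}
\label{eq:balanced}
0\le h(s_j)-h(s_i)\le d(s_i,s_j)\qquad\text{for all }i<j.
\end{equation}
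For an entry $s$ present before a request, let $\phi(s)$ be its heir if it is forgotten during that request, and $s$ itself otherwise. We write $h$ and $h'$ for the heights before and after the request.

\begin{lemma}
\label{lem:heir}
The list is balanced after the insertion, after the raise, and after the final deletion. At the end of the update it has at most $n-1$ entries, the newest of which is $u$. Moreover, $\phi(s)$ is in the new list and
\begin{equation}
\label{eq:heir}
h'(\phi(s))+d(s,\phi(s))\le h(s)+\rho
\end{equation}
for every entry $s$ of the old list.
\end{lemma}

\begin{proof}
The initial list is balanced. An insertion keeps only entries with $h(s)<d(s,u)$, so it preserves \eqref{eq:balanced}. A raise reduces the slack of each pair $l<l'$ by $(l'-l)t$, which is at most that slack by the choice of $t$. It also keeps the heights in order. Deleting an entry other than $s_0$ preserves balance. The race neither raises nor forgets $u=s_0$.

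If $s$ is forgotten at the insertion, the left side of \eqref{eq:heir} is $d(s,u)\le h(s)$. If $s$ survives, it rises by at most $(n-1)t$. If $s=s_j$ is forgotten in the race, then
\[
h'(s_i)+d(s_i,s_j)=h(s_i)+it+\sigma_{ij}+h(s_j)-h(s_i)=h(s_j)+jt+e\le h(s_j)+\rho. \qedhere
\]
\end{proof}

\subsection{The Cost of Forgetting}
\label{ssec:cost}

From now on, fix an optimal offline solution. By the triangle inequality, we may assume that at each request it moves only the server that serves the request, possibly by distance $0$. Let $a_v$ denote the current position of offline server $v$.

\begin{theorem}
\label{thm:race}
On every request sequence, the durations and residues satisfy
\[
(n-k)\sum t\le\OPT+k\sum e .
\]
In particular, the exact race has $R\le\frac{n-1}{n-k}\,\OPT$.
\end{theorem}

\begin{proof}
Call an entry \emph{captive} to $v$ if it is the starting position of $v$, or a request that $v$ served. Every entry is captive to exactly one server. For an entry $o$ captive to $v$, let $\lambda(o)$ be the distance that $v$ has travelled since it was at $o$.

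Each server $v$ also has a \emph{guide} $g_v$ in the list. Initially this is its starting position. When $v$ serves a request, the new entry becomes its guide. When a guide is forgotten, its heir takes over. Heirs are newer than the entries they replace, so $g_v$ is at least as new as every entry captive to $v$. Define
\[
y_v=h(g_v)+d(g_v,a_v),\qquad
P_v=\max\{\lambda(o)+y_v-h(o): o\in S\text{ is captive to }v\},
\]
with $P_v=0$ if $v$ has no captive entry. Initially all $P_v$ are $0$.

We need two facts about a balanced list. First, the maximum is attained at the oldest captive entry $o_v$. Indeed, if $o$ is a newer captive entry, then $\lambda(o_v)-\lambda(o)\ge d(o_v,o)\ge h(o_v)-h(o)$. Second, $P_v\ge0$. Indeed, $g_v$ is at least as new as $o_v$, so
\[
h(o_v)-h(g_v)\le d(o_v,g_v)\le\lambda(o_v)+d(a_v,g_v).
\]
We now follow $\sum_vP_v$ through the three steps of an update.

\medskip
\noindent$\bullet$ \emph{Step (i): the insertion.} Suppose offline server $v$ moves a distance $\ell$ to serve $u$. Then $y_v$ drops to $0$, each of its old terms increases by at most $\ell$, and its new term is $0$. Since $P_v$ was nonnegative, it increases by at most $\ell$.

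For another server $v'$, the guide changes only if it is an entry $s$ with $h(s)\ge d(s,u)$. In that case $d(u,a_{v'})\le h(s)+d(s,a_{v'})$, so $y_{v'}$ does not increase. Removing terms from the maximum cannot increase $P_{v'}$, even if all are removed, because $P_{v'}\ge0$.

\medskip
\noindent$\bullet$ \emph{Step (ii): the raise.} Suppose $v$ has $n_v\ge1$ captive entries. The list is balanced before and after the raise, so the maximum is attained at $o_v$ both times. Hence $P_v$ decreases by exactly
\[
\bigl(\rank(o_v)-\rank(g_v)\bigr)\,t .
\]
All $n_v$ captive entries have ranks between $\rank(g_v)$ and $\rank(o_v)$, so this is at least $(n_v-1)t$. The numbers $n_v$ sum to $n$, and there are at most $k$ of them. So $\sum_vP_v$ decreases by at least $(n-k)t$.

\medskip
\noindent$\bullet$ \emph{Step (iii): the deletion.} After the raise, $h(s_i)+d(s_i,s_j)=h(s_j)+e$. Replacing the guide $s_j$ by $s_i$ therefore increases $y_v$ by at most $e$. Removing the term of $s_j$ does not increase any $P_v$. So $\sum_vP_v$ increases by at most $ke$.

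\medskip
The sum starts at $0$ and ends nonnegative, which proves the first claim. For the exact race, $e=0$ and $R=(n-1)\sum t$.
\end{proof}

Taking $n=2k$ gives $R\le(2-1/k)\,\OPT$, which is Main Result 1.

\section{Serving Requests in General Metric Spaces}
\label{sec:serve}

\subsection{The Tree of a List}
\label{ssec:tree}

Let $S$ be a balanced list. For entries $s,s'$, define the \emph{link weight}
\[
w(s,s')=\tfrac12\bigl(h(s)+h(s')+d(s,s')\bigr).
\]
By \eqref{eq:balanced}, $w(s,s')\ge\max\{h(s),h(s')\}$. For $s\ne s'$, let the \emph{merge level} $m(s,s')$ be the minimum, over all paths of entries from $s$ to $s'$, of the largest link weight on the path. Set $m(s,s)=h(s)$. Concatenating paths gives $m(s,s'')\le\max\{m(s,s'),m(s',s'')\}$.

\begin{definition}[\textbf{Tree of a list}]
For each entry $s$, take a vertical ray of points $(s,r)$ with $r\ge h(s)$. Glue the rays of $s$ and $s'$ at all heights $r\ge m(s,s')$. The result is a tree $T(S)$ with path metric
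\begin{equation}
\label{eq:D}
D\bigl((s,r),(s',r')\bigr)=2\max\{r,r',m(s,s')\}-r-r'.
\end{equation}
A pair $(s,r)$ \emph{covers} a point $a\in M$ if $h(s)+d(s,a)\le r$.
\end{definition}

When a request changes the list from $S$ to $S'$, we carry pairs from $T(S)$ to $T(S')$ by the \emph{lift}
\[
(s,r)\longmapsto(\phi(s),\,r+\rho).
\]

\begin{lemma}
\label{lem:lift}
The lift maps $T(S)$ into $T(S')$ and increases no distance. If a pair covers $a$, so does its lift.
\end{lemma}

\begin{proof}
By \eqref{eq:heir}, $h'(\phi(s))\le r+\rho$, so the image is a point of $T(S')$. The same inequality gives
\[
h'(\phi(s))+d(\phi(s),a)\le h(s)+d(s,a)+\rho ,
\]
so covering is preserved. Applying \eqref{eq:heir} to both $s$ and $s'$, together with the triangle inequality, gives $w'(\phi(s),\phi(s'))\le w(s,s')+\rho$. Mapping an optimal path by $\phi$ then gives $m'(\phi(s),\phi(s'))\le m(s,s')+\rho$. In \eqref{eq:D}, the maximum thus grows by at most $\rho$, while $r$ and $r'$ each grow by exactly $\rho$.
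\end{proof}

The next lemma compares distances in the tree with distances in $M$.

\begin{lemma}
\label{lem:compare}
Let $S$ be the list after the update for request $u$, and suppose $(s,r)$ covers $a$. Then
\[
\frac{d(a,u)}{2n-3}\;\le\;D\bigl((s,r),(u,0)\bigr)\;\le\;r+d(a,u).
\]
\end{lemma}

\begin{proof}
Write $m=m(s,u)$, so that the middle term is $2\max\{r,m\}-r$.

For the upper bound, $m\le w(s,u)=\frac12(h(s)+d(s,u))\le\frac12(r+d(a,u))$. Hence the middle term is at most $\max\{r,d(a,u)\}$.

For the lower bound, the middle term is at least $\max\{r,m\}$. There is a simple path from $s$ to $u$ whose link weights are all at most $m$. It has at most $n-2$ links, each of length at most $2m$ in $M$. So
\[
d(a,u)\le d(a,s)+d(s,u)\le r+2(n-2)m\le(2n-3)\max\{r,m\}. \qedhere
\]
\end{proof}

\subsection{The Algorithm and its Competitive Ratio}
\label{ssec:alg}

We recall \emph{Double Coverage} for $k$ tokens and a target in a tree. A token is \emph{blocked} if another token lies on its path to the target. Among tokens at the same point, the one with least index blocks the others. All unblocked tokens move toward the target at unit speed until one arrives.

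\begin{lemma}[Chrobak and Larmore \cite{CLtree}]
\label{lem:dc}
For points $x_1,\ldots,x_k$ and $b_1,\ldots,b_k$ of a tree with path metric $D$, let
\[
\Phi=k\min_{\pi}\sum_iD(x_i,b_{\pi(i)})+\sum_{i<j}D(x_i,x_j),
\]
where $\pi$ ranges over permutations. If some $b_v$ is at the target, then running Double Coverage on the $x_i$ decreases $\Phi$ by at least the total distance moved.
\end{lemma}

Our algorithm keeps the list $S$, the positions $p_1,\ldots,p_k\in M$ of its servers, and tokens $x_1,\ldots,x_k\in T(S)$. Token $i$ starts at height $0$ on the entry of server $i$. On a request $u$, the algorithm does the following.
\begin{enumerate}[nolistsep]
\item Update the list as in Section \ref{ssec:formal}.
\item Lift all tokens to the new tree.
\item Run Double Coverage with target $(u,0)$.
\item Let $i$ be the least index of a token at $(u,0)$. Move server $i$ to $u$.
\end{enumerate}

\begin{theorem}
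\label{thm:serve}
Let $c_1$ be the sum of the pairwise distances between the starting positions. On every request sequence,
\[
\ALG\le(2n-3)\bigl(k\,\OPT+k^2R+c_1\bigr).
\]
\end{theorem}

\begin{proof}
For the analysis we place two more families of pairs in the tree, and lift them along with the tokens. Offline server $v$ has a \emph{marker} $b_v$, and online server $i$ has a \emph{shadow} $z_i$. Each starts at height $0$ on the entry of its server's starting position. When offline server $v$ serves $u$, we move $b_v$ to $(u,0)$ between steps 2 and 3. When online server $i$ serves $u$, we reset $z_i$ to $(u,0)$ after step 4.

By Lemma \ref{lem:lift}, a marker or shadow always covers the point where its server last served a request, or its starting position if there is none. Let $C_b$ be the total tree distance of the marker moves, and $C_x$ the total distance moved by tokens in step 3. Lifts are not counted in either.

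\medskip
\noindent$\bullet$ \emph{The markers move little.} Suppose $v$ moves a distance $\ell$ to serve $u$. By Lemma \ref{lem:compare}, $b_v$ moves at most $r+\ell$, where $r$ is its height just before the move. This height is at most the sum of the rises since $b_v$ was last at height $0$ on its own entry. Each rise is therefore counted at most once for each of the $k$ markers, and
\[
C_b\le\OPT+kR .
\]

\noindent$\bullet$ \emph{The tokens move little.} Consider the potential $\Phi\ge0$ of Lemma \ref{lem:dc} for the tokens and markers. Initially each token coincides with a marker, and $D((s,0),(s',0))\le2w(s,s')=d(s,s')$. So the initial potential is at most $c_1$. A lift does not increase $\Phi$, by Lemma \ref{lem:lift}. A marker move increases it by at most $k$ times the length of the move. Step 3 decreases it by at least the distance moved by the tokens. Hence
\[
C_x\le kC_b+c_1 .
\]

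\noindent$\bullet$ \emph{The servers move little.} At the start, and just after server $i$ serves a request, $z_i$ and $x_i$ coincide. Lifts do not increase the distance between them. So $D(z_i,x_i)$ is at most the distance that token $i$ has moved in step 3 since that moment. When server $i$ next serves a request $u$, we have $x_i=(u,0)$, and $z_i$ covers $p_i$. Lemma \ref{lem:compare} gives $d(p_i,u)\le(2n-3)D(z_i,x_i)$. Summing over all requests,
\[
\ALG\le(2n-3)\,C_x .
\]
The three bounds together prove the theorem.
\end{proof}

\begin{corollary}
\label{cor:ratio}
With the exact race, the algorithm is $8k^3$-competitive for $n=2k$, and $2k^4$-competitive for $n=k+1$.
\end{corollary}

\begin{proof}
For $n=2k$, Theorem \ref{thm:race} gives $R\le2\,\OPT$. By Theorem \ref{thm:serve}, the ratio is at most $(4k-3)\,k\,(1+2k)\le8k^3$. For $n=k+1$ we have $R\le k\,\OPT$, and the ratio is at most $(2k-1)\,k\,(1+k^2)=2k^4-k(k-1)^2$.
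\end{proof}

\section{The Efficiency of the Algorithm}
\label{sec:efficiency}

The algorithm never refers to a forgotten request, except as the current position of one of its servers. It remains to check that each step is fast.

\begin{theorem}
\label{thm:time}
For $n\le2k$, the algorithm can be implemented with $O(k)$ words of memory and $O(k^2)$ time per request.
\end{theorem}

\begin{proof}
The state consists of fewer than $2k$ entries with their heights, $k$ server positions, and $k$ pairs. Step 1 scans all pairs of entries once, keeping only the best. Step 2 takes $O(k)$ time.

For step 3, compute a minimum spanning tree of the entries under the weights $w$. Prim's algorithm does this in $O(k^2)$ time and $O(k)$ space. For $s\ne s'$, the level $m(s,s')$ is the largest weight on the path from $s$ to $s'$ in this spanning tree. So one traversal gives $m(s,\cdot)$, and by \eqref{eq:D} all distances from one token, in $O(k)$ time and space.

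Let $D_i$ be the distance from token $i$ to the target, and $D_{ij}$ the distance between tokens $i$ and $j$. For this step only, number the tokens in increasing order of $D_i$, breaking ties by the original index. A moving token can be blocked only by an earlier one, and a blocked token stays blocked. Token $1$ moves the distance $\delta_1=D_1$. We claim that token $i>1$ moves the distance
\begin{equation}
\label{eq:stop}
\delta_i=\min_{j<i}\tfrac12\,(D_j+D_{ij}-D_i).
\end{equation}
The $j$th term is the distance from token $j$ to the point where its route joins that of token $i$. So it is the time at which $j$ would block $i$ if $j$ never stopped, and $i$ cannot be blocked before time $\delta_i$. Now let $j$ be the earliest token attaining the minimum. If $j$ were blocked before time $\delta_i$, the blocking token would be earlier than $j$ and ahead of it on its route. That token's term would then be at most $\delta_i$, contradicting the choice of $j$. So $j$ does block $i$ at time $\delta_i$, and the claim follows.

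Formula \eqref{eq:stop} takes $O(k)$ time per token. A token at $(s,r)$ first climbs to height $\max\{r,m(s,u)\}$ and then descends the ray of $u$. Its new position is $(s,r+\delta_i)$ if $r+\delta_i$ is at most that height, and $(u,D_i-\delta_i)$ otherwise.
\end{proof}

Corollary \ref{cor:ratio} and Theorem \ref{thm:time} give Main Result 2.

\section{Discussion}
\label{sec:discussion}

Our result settles the existence of a fast deterministic competitive algorithm. It does not determine the best ratio of such an algorithm: we know no lower bound beyond the general bound $k$. Our ratio is a product of three factors of order $k$. One comes from Double Coverage, one from replacing a list of $2k$ points by a tree, and one from lifting all $k$ markers in every race. Whether ratio $O(k)$ is possible with time and memory polynomial in $k$ remains open.

The algorithm asks for distances to remembered points that may no longer hold a server. It is therefore not \emph{trackless} in the sense of Bein and Larmore \cite{BL}, and our result does not apply to that stricter model.

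The race itself is independent of how requests are served. Its analysis uses only that the offline solution consists of $k$ paths through the requests. As in the treasure-hunt game, the designer does not need to know which agent holds which items, because every link is charged at the same rate. The race may therefore be useful for other online problems with a few mobile offline resources.

\section{Additional theorems}
\label{sec:additional}

The exact race divides by differences of ranks, so its numbers can become long. The following version avoids this.

\begin{theorem}
\label{thm:bits}
Suppose all distances are integers, bounded by a known $\Delta$. Then there is a deterministic $8k^3$-competitive algorithm that stores $O(k)$ points and $O(k)$ integers of $O(\log(k\Delta))$ bits, and performs $O(k^2)$ operations per request.
\end{theorem}

\begin{proof}
Multiply all distances by $Q=12k^4$, which does not change competitive ratios. All lengths below, including $\OPT$, refer to the scaled metric. Run the algorithm with $n=2k$ and two changes:
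\begin{itemize}[nolistsep]
\item each race has duration $t=\lfloor\sigma_{ij}/(j-i)\rfloor$;
\item the lift is capped, sending $(s,r)$ to $(\phi(s),\min\{r+\rho,H\})$, where $H=2Q\Delta$.
\end{itemize}

\medskip
\noindent$\bullet$ \emph{The numbers are short.} Heights of entries are integers, and by \eqref{eq:balanced} they are at most $Q\Delta$. Merge levels are multiples of $\frac12$ and are less than $H$. Suppose the token heights are multiples of $\frac12$. Each $\delta_i$ is the distance from a token to a token, a branch point or the target, so it is also a multiple of $\frac12$. Double Coverage never raises a token above $H$. By induction, all token heights are multiples of $\frac12$ in $[0,H]$. Theorem \ref{thm:time} applies as before.

\medskip
\noindent$\bullet$ \emph{The cap is harmless.} Above height $H$ the tree is a single ray, so capping increases no distance. Capping also preserves covering, because $h(s)+d(s,a)\le H$ for every entry $s$ and point $a$. So Lemma \ref{lem:lift} holds for the capped lift. Heights of markers are only reduced by the cap, so Theorem \ref{thm:serve} holds as well.

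\medskip
\noindent$\bullet$ \emph{There are few races.} Let $N$ be the number of races. Suppose a race is run at request $u$. Then the insertion forgot nothing, so no old entry was located at $u$. Let $v$ be the offline server that serves $u$. If $v$ moves, it moves at least $Q$. Otherwise $a_v=u$, and just before the request $y_v\ge d(g_v,u)\ge Q$, in the notation of Theorem \ref{thm:race}. By \eqref{eq:heir}, $y_v$ is at most the sum of the rises since the insertion of the last request that $v$ served, or since the start. Each rise is counted at most once per server, so
\[
QN\le\OPT+kR .
\]

\noindent$\bullet$ \emph{The total rise is small.} Every residue is less than $2k$. Theorem \ref{thm:race} gives $\sum t\le\OPT/k+\sum e$. Hence
\[
R=(2k-1)\sum t+\sum e\le\Bigl(2-\frac1k\Bigr)\OPT+4k^2N\le\Bigl(2-\frac1k\Bigr)\OPT+\frac{\OPT+R}{3k}.
\]
Rearranging gives $\bigl(1-\frac1{3k}\bigr)R\le2\bigl(1-\frac1{3k}\bigr)\OPT$, so $R\le2\,\OPT$. By Theorem \ref{thm:serve}, the ratio is at most $(4k-3)\,k\,(1+2k)\le8k^3$.
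\end{proof}

\end{document}
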